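\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
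\DeclareMathOperator{\dist}{dist}

\title{Mesoscopic structure of the Gibbs measure of log-correlated Gaussian fields at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
At or below the critical temperature, points sampled from the Gibbs measure of a log-correlated Gaussian field in a domain of size $N$ are rarely at a mesoscopic distance from each other.
We show that this event has probability of order $(\log N)^{-1/2}$ and we compute the constant.
More generally, up to an error $o((\log N)^{-1/2})$, any number of samples cluster across scales like a Bolthausen--Sznitman coalescent run with an explicit clock.
Thus the one-step replica symmetry breaking of these fields becomes a full one at the next order.
The results hold in every dimension under a rough assumption on the covariance, and they cover the two-dimensional discrete Gaussian free field.
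\end{abstract}

\tableofcontents

\section{Introduction}

A log-correlated Gaussian field, on a region of $\Z^d$ with diameter of order $N$, is a centered Gaussian vector whose covariance at sites $x$ and $y$ is close to $\log(N/|x-y|)$.
The main example is the two-dimensional discrete Gaussian free field (DGFF).
The averages of such a field over smaller and smaller boxes around a site resemble a Brownian motion, and the motions attached to two sites nearly coincide until the boxes become smaller than the distance between them.
The field therefore looks like a branching random walk (BRW) with about $\log N$ generations, although in general there is no underlying tree and no independence between scales.

On the basis of this analogy, Carpentier and Le Doussal \cite{CLD} predicted that the Gibbs measure of a log-correlated field freezes in the same way as that of a directed polymer on a tree \cite{DS}.
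Its limit is now well understood.
Physicists have also made predictions on the first correction to this limit, which is carried by the mesoscopic scales.
The purpose of this paper is to determine that correction.

\subsection{Definitions and previous results}

Let $d \geq 1$ and let $D \subset \R^d$ be a bounded domain with Lipschitz boundary.
For $N \geq 3$ and $\delta \in (0,1)$, we set
\[
t = \log N, \qquad V_N = ND \cap \Z^d, \qquad V_N^\delta = \{x \in V_N : \dist(x/N, D^c) \geq \delta\}.
\]
The \emph{overlap} of two sites is
\[
q(x,y) = \Bigl(1 - \frac{\log(|x-y| \vee 1)}{t}\Bigr)^+ \in [0,1].
\]
For $s \in (0,1)$, the inequality $q(x,y) > s$ means that $|x-y| < N^{1-s}$.

We consider centered Gaussian fields $\varphi = \varphi_N$ on $V_N$.
Our only assumption is that there exist $\kappa \in (0,1/10)$ and $C_0 > 0$ such that, for all $N$ and $\delta$,
\begin{equation}\label{eq:H}
\begin{aligned}
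\Var \varphi(x) &\leq t + C_0 t^\kappa, && x \in V_N, \\
|\Cov(\varphi(x),\varphi(y)) - t\,q(x,y)| &\leq C_0 \bigl(t^\kappa + \log(1/\delta)\bigr), && x,y \in V_N^\delta.
\end{aligned}
\end{equation}
The DGFF with zero boundary condition, normalized so that its covariance is $\pi/2$ times the Green function of simple random walk, satisfies \eqref{eq:H} with $1$ in place of $t^\kappa$.
This follows from domain monotonicity and the estimates for the Green function of a disc \cite[Section~6.3]{LL}.
The assumption also covers the four-dimensional membrane model in a box \cite{Schweiger}, and fields on a torus whose covariance is logarithmic up to a bounded error.

The \emph{Gibbs measure} at inverse temperature $\beta$ is the random probability measure $\cG_{\beta,N}$ on $V_N$ with weights proportional to $\e^{\beta\varphi(x)}$.
Given the field, let $x_1,x_2,\dots$ be independent samples from $\cG_{\beta,N}$, and write $q_{ij} = q(x_i,x_j)$.
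We denote by $\bP$ the joint law of the field and the samples, and by $\bE$ its expectation.
The law of $q_{12}$ under $\bP$ is the \emph{mean overlap distribution}.

The critical inverse temperature is $\beta_c = \sqrt{2d}$.
For a one-dimensional field and for the DGFF, Arguin and Zindy \cite{AZ14,AZ15} proved that, if $\beta > \beta_c$,
\begin{equation}\label{eq:first_order}
\bP(q_{12} \leq s) \xrightarrow[N\to\infty]{} \frac{\beta_c}{\beta}, \qquad s \in (0,1),
\end{equation}
and that the overlaps of several samples follow Poisson--Dirichlet statistics.
The limiting overlap takes only the values $0$ and $1$, which is known as one-step replica symmetry breaking.
The limit of the Gibbs measure itself was obtained by Madaule, Rhodes and Vargas \cite{MRV} for $\star$-scale invariant fields and by Biskup and Louidor \cite{BL} for the DGFF.
Ganguly and Nam \cite{GN} established the Poisson--Dirichlet law for a general class of fields.
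The absence of intermediate overlaps reflects a theorem of Ding and Zeitouni \cite{DZ}, extended in \cite{DRZ}: with probability tending to $1$, no two near-maxima are at a mesoscopic distance.

In what follows, $\beta \geq \beta_c$ is fixed and limits are taken as $N \to \infty$.
The positive constants $C$ and $c$ may change at each occurrence.
They may depend on $D$, $\beta$, $\kappa$, $C_0$ and the number of samples, but never on $N$.

\subsection{Main results}

For $s \in (0,1)$, define
\begin{equation}\label{eq:zeta}
\zeta_N(s) = \frac{\beta_c}{\beta} - \frac{\gamma(s)}{\beta\sqrt{\log N}},
\qquad \text{where} \quad
\gamma(s) = \sqrt{\frac{2}{\pi}} \times
\begin{cases}
\dfrac{1-2s}{\sqrt{s(1-s)}} & \text{if } \beta > \beta_c, \\[3mm]
\sqrt{\dfrac{1-s}{s}} & \text{if } \beta = \beta_c.
\end{cases}
\end{equation}
Our first theorem gives the second term in \eqref{eq:first_order}.

\begin{theorem}\label{thm:two}
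Assume \eqref{eq:H} and let $\beta \geq \beta_c$.
For every $s \in (0,1)$,
\[
\bP(q_{12} \leq s) = \zeta_N(s) + o\bigl((\log N)^{-1/2}\bigr).
\]
Moreover, for $0<a<b<1$,
\begin{enumerate}
\item if $\beta > \beta_c$, then
\[
\bP\bigl(N^{1-b} \leq |x_1-x_2| \leq N^{1-a}\bigr) \sim \frac{1}{\beta\sqrt{2\pi\log N}} \int_a^b \frac{\dd s}{s^{3/2}(1-s)^{3/2}},
\]
\item if $\beta = \beta_c$, then
\[
\bP\bigl(N^{1-b} \leq |x_1-x_2| \leq N^{1-a}\bigr) \sim \frac{1}{\beta_c\sqrt{2\pi\log N}} \int_a^b \frac{\dd s}{s^{3/2}(1-s)^{1/2}}.
\]
\end{enumerate}
\end{theorem}

The second theorem describes any number $n$ of samples with the same precision.
Let $\Pi_s$ be the partition of $\{1,\dots,n\}$ into the connected components of the graph in which $i$ and $j$ are adjacent when $|x_i-x_j| < N^{1-s}$.
Let $(\Gamma_\tau)_{\tau\geq0}$ be the \emph{Bolthausen--Sznitman coalescent} \cite{BS} on $\{1,\dots,n\}$.
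It starts from the singletons and, when there are $b$ blocks, any given $j \geq 2$ of them merge at rate $(j-2)!\,(b-j)!/(b-1)!$.

\begin{theorem}\label{thm:many}
Assume \eqref{eq:H}, let $\beta \geq \beta_c$ and set $\tau_N(s) = -\log\zeta_N(s)$.
For all $n \geq 1$ and $0<s_1<\dots<s_m<1$, the total variation distance between the laws of
\[
(\Pi_{s_1},\dots,\Pi_{s_m}) \qquad \text{and} \qquad (\Gamma_{\tau_N(s_1)},\dots,\Gamma_{\tau_N(s_m)})
\]
is $o((\log N)^{-1/2})$.
\end{theorem}

Both results come from a description of the field around a sample.
For $s \in (0,1]$, tile $\Z^d$ periodically with cubes of side $\lceil N^{1-s}\rceil$, and let $Q_s(x)$ be the cube containing $x$.
Let $\varphi_s(x)$ be the average of $\varphi$ over $Q_s(x)$, with $\varphi = 0$ outside $V_N$, and let $\varphi_0 = 0$.
We set
\[
X_s(x) = \frac{\beta_c s t - \varphi_s(x)}{\sqrt t}.
\]
We denote by $(\cB_s)_{s\in[0,1]}$ a normalized Brownian excursion if $\beta>\beta_c$, and a Brownian meander if $\beta = \beta_c$.

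\begin{theorem}\label{thm:path}
Assume \eqref{eq:H} and let $\beta \geq \beta_c$.
The finite-dimensional distributions of $X(x_1)$ converge to those of $\cB$, and $X(x_1)$ is asymptotically independent of the positions of the samples.
More precisely, for all $s_1,\dots,s_m \in (0,1]$, every bounded continuous $F$ and all deterministic functions $\Psi_N \colon V_N^n \to [0,1]$,
\[
\bE\bigl[\Psi_N(x_1,\dots,x_n)\, F(X_{s_1}(x_1),\dots,X_{s_m}(x_1))\bigr]
= \bE[\Psi_N(x_1,\dots,x_n)]\; \E[F(\cB_{s_1},\dots,\cB_{s_m})] + o(1).
\]
\end{theorem}

\begin{remark}
Assumption \eqref{eq:H} allows unbounded errors in the covariance.
Even when the errors are bounded, the centered maximum of the field need not converge in law, see the examples in \cite{DRZ}.
The constants in Theorems~\ref{thm:two} and~\ref{thm:many} are insensitive to such perturbations.
\end{remark}

\subsection{Comments, related literature and heuristics}

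\paragraph{Motivations.}
The two densities in Theorem~\ref{thm:two} were found by Derrida and Mottishaw \cite{DM16} for directed polymers on a tree, through a non-rigorous approximation by a generalized random energy model.
Within this approximation, they later found that the corrections have the structure of a full replica symmetry breaking \cite{DM18}.
Cao, Le Doussal, Rosso and Santachiara \cite{CRSL,CLRS} approached the question from the two-dimensional free field.
Using operator product expansions in Liouville field theory, they predicted that the behavior of the overlap is universal among log-correlated fields, Euclidean as well as hierarchical.

Theorems~\ref{thm:two} and~\ref{thm:many} prove this universality for Euclidean fields and $\beta \geq \beta_c$, with the exact constants.
To our knowledge, even the order $(\log N)^{-1/2}$ had not been established for any such field.
For the polynomial exponents of annealed moments of the Gibbs weights, see Wong \cite{Wong}.

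\paragraph{The barrier.}
Our starting point is an idea of Chataignier and Pain \cite{CP}, who studied branching Brownian motion at high temperature.
To estimate a mean overlap, they tilt the law of the process by the weights of both samples, which drives their common trajectory upwards.
They observe that the gain saturates because Gibbs weights are at most $1$.
The normalization of the Gibbs measure therefore acts as a linear barrier and, when $\beta$ is large enough, an atypical overlap is produced by a trajectory that reaches the barrier at the time when the two samples separate.

The same principle applies to our fields at low temperature.
Saturation lets us replace $\beta$ with $\beta_c$ in the tilt, see \eqref{eq:saturation}.
It follows that $X(x_1)$ is almost non-negative, and that it almost vanishes at time $q_{12}$.
This is Lemma~\ref{lem:barrier}.
The exceptional event there has probability much smaller than $t^{-1/2}$, so the conclusion remains valid on the rare event that we want to measure.

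\paragraph{From the barrier to the constant.}
In \cite{CP}, the cost of the barrier is then estimated up to constant factors, with a spinal decomposition and ballot theorems.
Under \eqref{eq:H} these tools are not available, and we proceed differently.
For a test function $h$ with $h(0)=h(1)=0$, Gaussian integration by parts gives
\begin{equation}\label{eq:heuristic}
\bE\Bigl[\Phi(X) \int_0^1 h' \dd X - \partial_h\Phi(X)\Bigr] \approx \beta\sqrt t\; \bE[\Phi(X)\, h(q_{12})], \qquad X = X(x_1).
\end{equation}
For a Brownian bridge the left-hand side would vanish.
So the rescaled overlap distribution is a force acting on the trajectory.
This force is non-negative and, by the previous paragraph, it acts only at contact with the barrier.
We show that these two properties force $X$ to converge to $\cB$.
Taking $\Phi=1$ then identifies the limiting density of $q_{12}$ with $-(\beta\sqrt t)^{-1} \frac{\mathrm d^2}{\mathrm ds^2}\E[\cB_s]$.

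Integration by parts was used at leading order by Bovier and Kurkova \cite{BK} and in \cite{AZ14,AZ15}, to relate the overlap to a perturbed free energy.
For $\beta>\beta_c$, the limit of \eqref{eq:heuristic} is Zambotti's integration by parts formula for the Brownian excursion \cite{Zambotti}, whose boundary term carries the density $(2\pi s^3(1-s)^3)^{-1/2}$.
We do not need his formula, but it explains why this density appears.
For the BRW, the convergence of the trajectory of a sample is due to Madaule \cite{Madaule} at $\beta_c$ and to Chen, Madaule and Mallein \cite{CMM} above $\beta_c$.
Their proofs rely on the branching property.

\paragraph{Several samples.}
The Ghirlanda--Guerra identities \cite{GG} are known to hold with an error $o(1)$ in several log-correlated models, see \cite{AZ14,AZ15} and, for a recent instance, \cite{Ouimet}.
The independence in Theorem~\ref{thm:path} reduces this error to $o(t^{-1/2})$.
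Theorem~\ref{thm:many} then follows from the classical fact that these identities, together with ultrametricity, determine the law of the overlaps \cite{Panchenko}.
Since $\zeta_N$ is strictly increasing, the Gibbs measure behaves at this precision like a Ruelle cascade with a continuum of levels.
For example, \eqref{eq:product} below shows that, given $q_{12} \in [a,b]$, both $q_{13}$ and $q_{23}$ belong to $[a,b]$ with probability tending to $\beta_c/(2\beta)$.

\subsection{Organization of the paper}

In Section~\ref{sec:prelim}, we bound the partition function from below, establish the barrier estimates and the integration by parts formula, and characterize the law of $\cB$.
Theorem~\ref{thm:path} is proved in Section~\ref{sec:path}.
Theorems~\ref{thm:two} and~\ref{thm:many} are deduced from it in Section~\ref{sec:overlap}.

\section{Preliminary results}
\label{sec:prelim}

From now on, \eqref{eq:H} holds and $N$ is large.
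We set
\[
v = t^\kappa, \qquad w = t^{1/10}, \qquad U = V_N^{\delta} \ \text{ with } \ \delta = \e^{-w}.
\]
Thus $v = o(w)$ and $\sqrt t = w^5$.
A quantity is called \emph{negligible} if it is $O(t^{-k})$ for every $k$.
We often use the identity $\beta_c^2/2 = d$.

\subsection{The partition function}

We need two known facts.
The first is Kahane's inequality \cite{Kahane}.
If $Y$ and $Y'$ are centered Gaussian vectors with $\Cov(Y_i,Y_j) \leq \Cov(Y'_i,Y'_j)$ for all $i,j$, and if $F$ is bounded and convex on $[0,\infty)$, then
\[
\E\Bigl[F\Bigl(\sum_i \e^{Y_i - \Var Y_i/2}\Bigr)\Bigr] \leq \E\Bigl[F\Bigl(\sum_i \e^{Y'_i - \Var Y'_i/2}\Bigr)\Bigr].
\]
The second concerns the modified BRW of Bramson and Zeitouni \cite{BZ}, see \cite[Theorem~1.2 and Section~2.1]{DRZ} for general $d$.
For $N'$ a power of $2$, this is a centered Gaussian field on a cube of side $N'$.
Its variance is $\log N' + O(1)$, its covariance is at least $\log(N'/(|x-y|\vee1)) - C$, and its maximum minus $\beta_c\log N' - \frac{3}{2\beta_c}\log\log N'$ is tight.

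\begin{lemma}\label{lem:Z}
There exists $C_1>0$ such that the complement of
\[
A = \Bigl\{\sum_{x\in U} \e^{\beta\varphi(x)} \geq \e^{\beta\beta_c t - C_1 v}\Bigr\}
\]
has negligible probability.
\end{lemma}

\begin{proof}
We adapt the argument used in \cite{DRZ} for the left tail of the maximum.
Let $N'$ be the power of $2$ in $[N\e^{-v},2N\e^{-v})$.
For a small fixed $\delta_0$, the set $V_N^{\delta_0} \subset U$ contains $J \geq c\,\e^{dv}$ cubes of side $N'$ at mutual distances at least $N'$.
Call their union $\Lambda$.
Define $\varphi'$ on $\Lambda$ by placing independent modified BRWs in the cubes and adding $\sqrt{C_2 v}\,g$, where $g$ is an independent standard Gaussian variable.
By \eqref{eq:H}, if $C_2$ is large enough, the covariance of $\varphi'$ dominates that of $\varphi$ on $\Lambda$.

Let $W = \sum_{x\in\Lambda} \e^{\beta\varphi(x) - \beta^2\Var\varphi(x)/2}$, and define $W'$ similarly from $\varphi'$.
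With probability at least $1 - 2^{-J} - \e^{-v/2}$, we have $g \geq -\sqrt v$ and one of the modified BRWs exceeds $\beta_c\log N' - C\log t$.
In that case $W' \geq z$, where $z = \e^{\beta\beta_c t - \beta^2t/2 - C_3v}$ for a suitable $C_3$.
Kahane's inequality with $F(y) = \exp(-\e^v y/z)$ gives
\[
\P(W \leq \e^{-v}z) \leq \e\,\E[F(W)] \leq \e\,\E[F(W')] \leq \e\bigl(2^{-J} + \e^{-v/2} + \exp(-\e^v)\bigr),
\]
which is negligible.
Since $\Var\varphi \geq t - Cv$ on $\Lambda$, the lemma follows.
\end{proof}

Let $G$ be either $\cG_{\beta,N}$ or $\cG_{\beta,N}(\cdot \mid U)$.
Gibbs weights are at most $1$, and $1\wedge y \leq y^{\beta_c/\beta}$ for $y \geq 0$.
Hence, on the event $A$,
\begin{equation}\label{eq:saturation}
G(x) \leq 1 \wedge \e^{\beta(\varphi(x)-\beta_ct) + C_1v} \leq \e^{\beta_c(\varphi(x)-\beta_ct) + C_1v}.
\end{equation}
Since $D$ is Lipschitz, $V_N\setminus U$ has at most $C\e^{-w}N^d$ points.
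By \eqref{eq:saturation} and the first line of \eqref{eq:H},
\[
\E[\cG_{\beta,N}(V_N\setminus U)] \leq \P(A^c) + \e^{-w+Cv},
\]
which is negligible.
It is therefore enough to prove the three theorems for samples from $G = \cG_{\beta,N}(\cdot\mid U)$.
\emph{In the rest of the paper, $\bP$ and $\bE$ refer to such samples}, and $\|\cdot\|_p$ is the norm of $L^p(\bP)$.

\subsection{Local averages}

Let $\eta$ be the power of $2$ in $[w^{-8},2w^{-8})$.
If $s \geq \eta$ and $x\in U$, the cube $Q_s(x)$ has side at most $N\e^{-w^2}+1$, so it is contained in $V_N^{\delta}$ for $\delta = \e^{-w}/2$.

\begin{lemma}\label{lem:cov}
Uniformly in $x,y\in U$ and $s,s' \in \{0\}\cup[\eta,1]$,
\[
\Cov(\varphi_s(x),\varphi_{s'}(y)) = t\,\bigl(s\wedge s'\wedge q(x,y)\bigr) + O(w).
\]
\end{lemma}

\begin{proof}
We may assume that $\eta \leq s\leq s'$.
Let $\ell$ be the side of $Q_s(x)$.
By \eqref{eq:H}, it suffices to show that the average of $\log(|x'-y'|\vee1)$ over $x'\in Q_s(x)$ and $y'\in Q_{s'}(y)$ equals $\log(\ell\vee|x-y|)+O(1)$.
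The upper bound follows from the triangle inequality, and so does the lower bound if $|x-y| \geq 4\sqrt d\,\ell$.
Otherwise, the lower bound holds because, for any $y'$, the average of $\log(\ell/(|x'-y'|\vee1))$ over $x'$ in a cube of side $\ell$ is at most $C$.
\end{proof}

Let $\bS = \eta\Z\cap[0,1]$.
We denote by $\cH_N$ the space of continuous functions on $[0,1]$ that vanish at $0$ and are affine between consecutive points of $\bS$.
The \emph{trajectory} of the first sample is the random element $\xi$ of $\cH_N$ defined by
\[
\xi_s = X_s(x_1), \qquad s\in\bS.
\]
We have $\max|\xi| \leq \beta_c\sqrt t + \max|\varphi|/\sqrt t$, so $\max|\xi|$ is $O(\sqrt t)$ in every $L^p$.
By the Cauchy--Schwarz inequality, if a random variable is bounded by a fixed polynomial in $t$ and $\max|\xi|$, then an event of negligible probability makes a negligible contribution to its expectation.
We use this without further mention.

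\subsection{The barrier}

We set $\eps = 3w^{-3}$.

\begin{lemma}\label{lem:barrier}
There is an event $\cE$, with $\bP(\cE^c)$ negligible, on which
\begin{enumerate}
\item\label{it:incr} $|\xi_s-\xi_{s'}| \leq w\sqrt{|s-s'|}$ for all $s,s'\in\bS$,
\item\label{it:pos} $\xi_s \geq -\eps$ for all $s\in[0,1]$,
\item\label{it:contact} $\xi_{q_{12}} \leq \eps$,
\item\label{it:end} $\xi_1 \leq \eps$ if $\beta>\beta_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Z}, we may work on $A$.

\textbf{Increments:}
Let $s,s'\in\{0\}\cup[\eta,1]$, $r = |s-s'|\vee\eta$ and $\theta = \pm w/\sqrt r$.
Note that $|\theta| \leq \sqrt t$.
By \eqref{eq:saturation} and Lemma~\ref{lem:cov},
\[
\bE\bigl[\e^{\theta(X_s(x_1)-X_{s'}(x_1))}\one_A\bigr]
\leq \e^{C_1v}\sum_{x\in U}\E\bigl[\e^{\beta_c(\varphi(x)-\beta_ct)+\theta(X_s(x)-X_{s'}(x))}\bigr]
\leq \e^{\theta^2r/2+Cw}.
\]
Indeed, the mean $\theta\beta_c(s-s')\sqrt t$ of the second term in the exponent cancels its covariance with the first one, up to $O(w)$.
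By Markov's inequality,
\begin{equation}\label{eq:incr}
\bP\bigl(A,\ |X_s(x_1)-X_{s'}(x_1)| > w\sqrt{|s-s'|\vee\eta}\bigr) \leq 2\e^{-w^2/2+Cw}.
\end{equation}
A union bound gives \ref{it:incr}.

\textbf{Lower bound:}
For $s\in\bS\setminus\{0\}$, at most $C\e^{dst}$ cubes of the tiling at scale $s$ meet $U$.
By the exponential Markov inequality with parameter $\beta_c$, each of them satisfies $\varphi_s > \beta_cst+3w^2$ with probability at most $\e^{-dst-3\beta_cw^2+Cw}$.
This gives \ref{it:pos}.

\textbf{Contact:}
If $q_{12}<\eta$, then \ref{it:contact} follows from \ref{it:incr}.
Otherwise, $q_{12}\in[s,s+1/t)$ for some $s\leq1$ of the form $\eta+k/t$, with $k \geq 0$ an integer.
Fix such an $s$.
There are at most $C\e^{d(2-s)t}$ pairs $(x,y)\in U^2$ with $q(x,y)\in[s,s+1/t)$.
For each of them, Lemma~\ref{lem:cov} gives
\[
\Var\bigl(\varphi(x)+\varphi(y)-\varphi_s(x)\bigr) = (2-s)t+O(w).
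\]
We apply \eqref{eq:saturation} to both weights, and we bound the indicator of $\{X_s(x)>w^{-3}\}$ by $\e^{\beta_c(\beta_cst-\varphi_s(x)-w^2)}$.
Summing over these pairs, we get
\begin{align*}
&\bP\bigl(A,\ q_{12}\in[s,s+1/t),\ X_s(x_1)>w^{-3}\bigr) \\
&\qquad \leq \e^{2C_1v-\beta_cw^2-\beta_c^2(2-s)t}\sum_{(x,y)}\E\bigl[\e^{\beta_c(\varphi(x)+\varphi(y)-\varphi_s(x))}\bigr]
\leq \e^{-\beta_cw^2+Cw}.
\end{align*}
The two points of $\bS$ surrounding $q_{12}$ are within distance $2\eta$ of $s$.
By \eqref{eq:incr} and a union bound over $s$, we obtain $\xi_{q_{12}} \leq w^{-3}+w\sqrt{2\eta} \leq \eps$, except with negligible probability.

\textbf{Endpoint:}
By the first inequality in \eqref{eq:saturation},
\[
\bP(A,\ \xi_1>\eps) \leq \e^{-3(\beta-\beta_c)w^2+C_1v}\sum_{x\in U}\E\bigl[\e^{\beta_c(\varphi(x)-\beta_ct)}\bigr] \leq \e^{-3(\beta-\beta_c)w^2+Cv}.
\]
This gives \ref{it:end}.
\end{proof}

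\subsection{Integration by parts}

Every $h\in\cH_N$ can be written uniquely as $h(\cdot) = \sum_{s\in\bS\setminus\{0\}}c_s\,(s\wedge\cdot)$.
We set
\[
|h|_* = \sum_s|c_s|, \qquad \|h'\| = \Bigl(\int_0^1h'(s)^2\dd s\Bigr)^{1/2}, \qquad L_h(\xi) = \int_0^1h'\dd\xi = \sum_sc_s\xi_s.
\]
We view a function $\Phi$ on $\cH_N$ as a function of the coordinates $\xi_s$, $s\in\bS\setminus\{0\}$.
We write $\partial_h\Phi = \sum_sh(s)\,\partial_s\Phi$ for its derivative in the direction $h$, and $|\nabla\Phi| = \sum_s|\partial_s\Phi|$.
Inside expectations, such functions are evaluated at the trajectory $\xi$.

\begin{lemma}\label{lem:ibp}
Let $h\in\cH_N$, let $\Phi$ be of class $C^1$ with a gradient of polynomial growth, and let $\Psi = \Psi(x_1,\dots,x_n)$ be a deterministic function of the samples with values in $[0,1]$.
Then
\begin{equation}\label{eq:ibp}
\bE[\Psi\,(\Phi L_h-\partial_h\Phi)]
= \sqrt t\;\bE\Bigl[\Psi\,\Phi\,\Bigl(\beta_ch(1)-\beta\sum_{l=1}^nh(q_{1l})+n\beta\,h(q_{1,n+1})\Bigr)\Bigr]+\mathrm{Err},
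\end{equation}
where $|\mathrm{Err}| \leq Cw^{-4}\,|h|_*\,\bE\bigl[|\Phi|+w^{-5}|\nabla\Phi|\bigr]$ and $C$ does not depend on $h$, $\Phi$ or $\Psi$.
\end{lemma}

\begin{proof}
Fix $x_1,\dots,x_n\in U$ and consider the centered Gaussian variable
\[
g = \sum_sc_s\varphi_s(x_1) = \beta_ct\,h(1)-\sqrt t\,L_h(\xi).
\]
We apply the formula $\E[gF] = \sum_y\Cov(g,\varphi(y))\,\E[\partial F/\partial\varphi(y)]$ to $F = \Phi(\xi)\prod_{l}G(x_l)$.
By Lemma~\ref{lem:cov}, for $y\in U$ and $s\in\bS$,
\[
\Cov(g,\varphi(y)) = t\,h(q(x_1,y))+O(w|h|_*), \qquad \Cov(g,\varphi_s(x_1)) = t\,h(s)+O(w|h|_*).
\]
Differentiating $\Phi(\xi)$ therefore produces $-\sqrt t\,\partial_h\Phi+O(w|h|_*|\nabla\Phi|/\sqrt t)$.
The derivative of $\prod_lG(x_l)$ with respect to $\varphi(y)$ vanishes if $y\notin U$, and otherwise it equals
\[
\beta\Bigl(\sum_{l=1}^n\one_{x_l=y}-nG(y)\Bigr)\prod_lG(x_l).
\]
It remains to multiply by $\Psi$, sum over $x_1,\dots,x_n$, and divide by $\sqrt t = w^5$.
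\end{proof}

We say that $h$ is \emph{admissible} if $(\beta-\beta_c)h(1) = 0$.
We also abbreviate
\[
\bR[\,\cdot\,] = \beta\sqrt t\;\bE[\,\cdot\,].
\]
Since $q_{11}=1$, the case $n=1$ of the lemma gives, for admissible $h$,
\begin{equation}\label{eq:ibp1}
\bR[\Phi\,h(q_{12})] = \bE[\Phi L_h-\partial_h\Phi]+O\bigl(w^{-4}\,|h|_*\,\bE[|\Phi|+w^{-5}|\nabla\Phi|]\bigr).
\end{equation}

We shall apply this formula to a smooth version of the minimum.
For an interval $I\subset(0,1]$ with endpoints in $\bS$, let
\[
M_I = -\frac1t\log\sum_{s\in I\cap\bS}\e^{-t\xi_s}.
\]
The gradient of $M_I$ is a probability vector supported in $I$, and
\begin{equation}\label{eq:softmin}
M_I \leq \min_I\xi \leq M_I+\eps.
\end{equation}

\subsection{Brownian excursion and meander}

Let $\Omega$ be the space of continuous functions on $[0,1]$ vanishing at $0$, with the uniform norm.
Let $\cI$ be the family of intervals $[a,b]$ with dyadic rational endpoints such that $0<a<b<1$ if $\beta>\beta_c$, and $0<a<b=1$ if $\beta=\beta_c$.
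For $I\in\cI$, we define two classes of functions.
\begin{itemize}
\item $\cH(I)$ consists of the $h\in\Omega$ that vanish outside $I$ and are piecewise affine with finitely many dyadic break points. They are admissible.
\item $\cC(I)$ consists of the Lipschitz functions on $\Omega$ whose support is bounded and contained in $\{\min_I\omega\geq\delta\}$ for some $\delta>0$.
\end{itemize}
As before, $L_h(\omega) = \int_0^1h'\dd\omega$.
The next lemma turns an integration by parts formula into a resampling property, of the kind called Brownian Gibbs property in \cite{CH}.

\begin{lemma}\label{lem:char}
Let $\mu$ be a finite measure on $\Omega$.
Assume that $\mu$-almost every $\omega$ is positive on every $I\in\cI$, and satisfies $\omega_1=0$ if $\beta>\beta_c$.
Assume also that
\begin{equation}\label{eq:free}
\int(\Phi L_h-\partial_h\Phi)\dd\mu = 0
\end{equation}
for all $I\in\cI$, $h\in\cH(I)$ and $\Phi\in\cC(I)$ such that $\partial_h\Phi$ exists everywhere and is continuous.
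Then $\mu$ is a multiple of the law of $\cB$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is a probability measure.
Fix $I=[a,b]\in\cI$.

\textbf{Finite shifts:}
Let $h\in\cH(I)$, and assume that $\Phi$ and $\Phi(\cdot+h)$ both belong to $\cC(I)$.
We claim that
\begin{equation}\label{eq:shift}
\int\Phi(\omega+h)\,\e^{-L_h(\omega)-\|h'\|^2/2}\,\mu(\mathrm d\omega) = \int\Phi\dd\mu.
\end{equation}
Set $\Phi_u(\omega) = \Phi(\omega+uh)\,\e^{-uL_h(\omega)-u^2\|h'\|^2/2}$ and $\Theta = \int_0^1\Phi_u\dd u$.
If $\Phi_u(\omega)\neq0$ with $u \in [0,1]$, then $\omega+uh$ and $\omega+(u-1)h$ are at least $\delta$ on $I$, and by convexity so is $\omega$.
Hence $\Theta\in\cC(I)$.
A change of variable shows that
\[
\Theta(\omega+yh) = \e^{yL_h(\omega)+y^2\|h'\|^2/2}\int_y^{1+y}\Phi_u(\omega)\dd u.
\]
Therefore $\partial_h\Theta = L_h\Theta+\Phi_1-\Phi_0$, which is continuous.
Applying \eqref{eq:free} to $\Theta$ gives \eqref{eq:shift}.

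\textbf{Resampling:}
Let $(h_i)_{i\geq1}$ be the Schauder functions of $I$, that is, the primitives of its orthonormal Haar functions.
We include the constant Haar function only if $\beta=\beta_c$, so that $h_i \in \cH(I)$.
Every $\omega\in\Omega$ has a uniformly convergent expansion
\[
\omega = \bar\omega+\sum_{i\geq1}L_{h_i}(\omega)\,h_i.
\]
Here $\bar\omega$ is continuous and agrees with $\omega$ outside $I$. On $I$, it is affine if $\beta>\beta_c$ and constant if $\beta=\beta_c$.
Let $\omega$ have law $\mu$, and let $\omega^{(k)}$ be obtained by replacing the first $k$ coefficients with the first $k$ terms of an independent sequence of i.i.d.\ standard Gaussian variables.
As $k\to\infty$, $\omega^{(k)}$ converges uniformly to a path $\omega'$.
Given $\omega$, this path agrees with $\omega$ outside $I$. On $I$, it is a Brownian bridge if $\beta>\beta_c$ and a Brownian motion if $\beta=\beta_c$.

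Let $f,g\in\cC(I)$.
Write $Z = (L_{h_1},\dots,L_{h_k})$ and $h_z = \sum_{i\leq k}z_ih_i$ for $z \in \R^k$, and let $\phi$ be the standard Gaussian density on $\R^k$.
Applying \eqref{eq:shift} with $h=h_z$ and $\Phi(\omega) = f(\omega-h_z)\,g(\omega)\,\phi(Z(\omega)-z)$, we find
\[
\E\bigl[f(\omega)\,g(\omega+h_z)\,\phi(Z(\omega)+z)\bigr] = \E\bigl[f(\omega-h_z)\,g(\omega)\,\phi(Z(\omega)-z)\bigr].
\]
Integrating over $z$ gives $\E[f(\omega)g(\omega^{(k)})] = \E[f(\omega^{(k)})g(\omega)]$.
We let $k\to\infty$ and use the monotone class theorem.
It follows that the law of $(\omega,\omega')$ restricted to $O\times O$ is symmetric, where $O = \{\min_I\omega>0\}$.

Set $p(\bar\omega) = \P(\omega'\in O\mid\bar\omega)$, which is almost surely positive.
Since $\omega\in O$ almost surely and $\overline{\omega'} = \bar\omega$, every measurable $F\geq0$ satisfies
\[
\E[F(\omega)] = \E\Bigl[\frac{F(\omega)\one_O(\omega')}{p(\bar\omega)}\Bigr] = \E\Bigl[\frac{F(\omega')\one_O(\omega')}{p(\bar\omega)}\Bigr].
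\]
In other words, given $\bar\omega$, the restriction of $\omega$ to $I$ is a Brownian bridge, or a Brownian motion, conditioned to stay positive.

\textbf{Conclusion:}
Let $a\to0$, and also $b\to1$ if $\beta>\beta_c$.
The prescribed boundary values tend to $0$ almost surely.
The finite-dimensional distributions of the conditioned process then converge to those of $\cB$, as one sees from the transition density of Brownian motion killed at $0$ (see \cite{DIM}).
We conclude by dominated convergence.
\end{proof}

\begin{lemma}\label{lem:mean}
For $s\in(0,1)$, we have $\frac{\mathrm d}{\mathrm ds}\E[\cB_s] = \gamma(s)$, where $\gamma$ is defined in \eqref{eq:zeta}.
\end{lemma}

\begin{proof}
We use the one-dimensional marginals given in \cite{DIM}.
The excursion at time $s$ is distributed as $\sqrt{s(1-s)}$ times the norm of a standard Gaussian vector of $\R^3$.
Its mean is $\sqrt{8s(1-s)/\pi}$, whose derivative is $\gamma(s)$.

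The meander at time $s$ has density $s^{-3/2}y\,\e^{-y^2/2s}\,\P(|g|\leq y/\sqrt{1-s})$ on $(0,\infty)$, where $g$ is standard Gaussian.
With $\lambda = \sqrt{s/(1-s)}$, its mean is $\int_0^\infty z^2\e^{-z^2/2}\,\P(|g|\leq\lambda z)\dd z$.
The derivative of this expression in $\lambda$ is $2\sqrt{2/\pi}\,(1+\lambda^2)^{-2} = 2\sqrt{2/\pi}\,(1-s)^2$.
Multiplying by $\mathrm d\lambda/\mathrm ds = \frac12s^{-1/2}(1-s)^{-3/2}$ gives $\gamma(s)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:path}}
\label{sec:path}

The proof rests on the following two lemmas, which are established in Sections~\ref{sec:tight} and~\ref{sec:repulsion}.

\begin{lemma}\label{lem:tight}
For all $s,s'\in[0,1]$, we have $\|\xi_s-\xi_{s'}\|_4 \leq C|s-s'|^{1/3}$.
\end{lemma}

\begin{lemma}\label{lem:repulsion}
For every $I\in\cI$, there exists $C_I>0$ such that, for all $\delta>0$,
\[
\limsup_{N\to\infty}\bP\bigl(\min_I\xi<\delta\bigr) \leq C_I\,\delta.
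\]
\end{lemma}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Write $\Psi_N = \Psi_N(x_1,\dots,x_n)$ and define a measure on $\Omega$ by $\mu_N = \bE[\Psi_N\one_{\xi\in\cdot}]$.
It is dominated by the law of $\xi$.
By Lemma~\ref{lem:tight} and Kolmogorov's criterion, the sequence $(\mu_N)$ is tight.
Let $\mu$ be a subsequential limit.
By Lemma~\ref{lem:repulsion}, $\mu$-almost every path is positive on every $I\in\cI$.
If $\beta>\beta_c$, it vanishes at $1$ by Lemma~\ref{lem:barrier}.\ref{it:pos} and~\ref{it:end}.

Let us check \eqref{eq:free}.
Take $I$, $h$ and $\Phi$ as in Lemma~\ref{lem:char}.
For large $N$, we have $h\in\cH_N$, and $|h|_*$ does not depend on $N$.
Mollify the restriction of $\Phi$ to the finite-dimensional space $\cH_N$.
The mollified functions have $|\nabla \cdot|$ bounded by the Lipschitz constant of $\Phi$, and their derivatives in the direction $h$ converge boundedly to $\partial_h\Phi$.
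Hence \eqref{eq:ibp} holds for $\Phi$, with $\mathrm{Err} = O(w^{-4})$.

On the right-hand side of \eqref{eq:ibp}, we have $\beta_ch(1)-\beta h(q_{11}) = 0$ because $h$ is admissible.
For $l\geq2$, the product $\Phi(\xi)h(q_{1l})$ vanishes unless $q_{1l}\in I$ and $\min_I\xi\geq\delta$, where $\delta>0$ is fixed.
By Lemma~\ref{lem:barrier}.\ref{it:contact}, this event has negligible probability.
So the right-hand side tends to $0$.
Since $\Phi L_h-\partial_h\Phi$ is bounded and continuous, we obtain \eqref{eq:free}.

By Lemma~\ref{lem:char}, $\mu$ is the law of $\cB$ multiplied by the limit of $\bE[\Psi_N]$ along the subsequence.
It follows that, for every bounded continuous $F$ on $\Omega$,
\begin{equation}\label{eq:indep}
\bE[\Psi_N\,F(\xi)] = \bE[\Psi_N]\;\E[F(\cB)]+o(1).
\end{equation}
Finally, for fixed $s\in(0,1]$, \eqref{eq:incr} shows that $X_s(x_1)-\xi_s\to0$ in probability.
This proves the theorem.
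\end{proof}

\begin{remark}\label{rem:linear}
By Lemma~\ref{lem:tight}, $\xi_s$ is bounded in $L^4$.
Hence \eqref{eq:indep} also holds when $F(\xi)$ is a fixed linear combination of finitely many values of $\xi$.
\end{remark}

\subsection{Approximate concavity}

The left-hand side of \eqref{eq:ibp1} is non-negative when $\Phi$ and $h$ are.
We first deduce from this that $\xi$ cannot lie far below its chords.

In order to treat both regimes together, we set $T=1$ if $\beta>\beta_c$ and $T=2$ if $\beta=\beta_c$.
In the second case, we extend $\xi$ to $[0,2]$ by $\xi_{2-s} = \xi_s$.
Let $g$ be a continuous function on $[0,T]$ that vanishes at $0$ and $T$ and is affine between consecutive points of $\eta\Z$.
We define $\hat g$ on $[0,1]$ by $\hat g = g$ if $T=1$, and by $\hat g(s) = g(s)+g(2-s)$ if $T=2$.
Then $\hat g$ is an admissible element of $\cH_N$, and
\begin{equation}\label{eq:fold}
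L_{\hat g}(\xi) = \int_0^Tg'\dd\xi, \qquad \|\hat g'\|^2 \leq 2\int_0^Tg'(s)^2\dd s.
\end{equation}

An interval $I=[a,b]\subset[0,T]$ is called \emph{regular} if its endpoints are in $\eta\Z$ and its length $|I|$ is a power of $2$.
For such an interval, let
\[
K_I = \max_{s\in I}\Bigl(\frac{b-s}{b-a}\,\xi_a+\frac{s-a}{b-a}\,\xi_b-\xi_s\Bigr) \geq 0.
\]

\begin{lemma}\label{lem:concave}
For every regular interval $I$, we have $\|K_I\|_4 \leq C\sqrt{|I|}$.
\end{lemma}

\begin{proof}
If $|I|=\eta$, then $K_I=0$.
Otherwise, let $\Delta_I = \xi_{(a+b)/2}-(\xi_a+\xi_b)/2$, and let $\Delta_I^-$ be its negative part.
We have $\Delta_I = L_h$ for $h=\hat g$ and $g = \frac12\dist(\cdot,\R\setminus I)$.
This function satisfies $h\geq0$, $|h|_*\leq2$ and $\partial_hL_h = \|h'\|^2 \leq |I|$.

We apply \eqref{eq:ibp1} to $\Phi = (\Delta_I^-)^3$.
The left-hand side is non-negative, so $y = \|\Delta_I^-\|_4$ satisfies
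\[
y^4 \leq 3|I|\,y^2+Cw^{-4}y^3+Cw^{-9}y^2.
\]
Since $w^{-8}\leq|I|$, we get $y\leq C\sqrt{|I|}$.

Now subdivide $I$ dyadically, down to intervals of length $\eta$.
From step $k$ to step $k+1$, the linear interpolation of $\xi$ decreases by at most $\max_{I'}\Delta_{I'}^-$, where $I'$ runs over the $2^k$ intervals of step $k$.
Therefore
\[
\|K_I\|_4 \leq C\sum_{k\geq0}2^{k/4}\sqrt{2^{-k}|I|} \leq C\sqrt{|I|}. \qedhere
\]
\end{proof}

\subsection{Tightness}
\label{sec:tight}

A non-negative concave function that vanishes at an interior point vanishes everywhere.
In the same way, Lemma~\ref{lem:concave} makes $\xi$ small around a contact with the barrier.
Through \eqref{eq:ibp1}, this bounds the force that the barrier can exert.

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
Since $\xi$ is affine between the points of $\bS$, it suffices to consider distinct $s,s'\in\bS$.
Set $r = |s-s'| \geq w^{-8}$ and $\rho(q) = \dist(q,\{0,T\})$.
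For $q\in[0,1]$, define
\[
\chi(q) = s\wedge q-s'\wedge q-(s-s')\,q\,\one_{T=1}.
\]
This function is admissible, with $|\chi|_*\leq3$, $\|\chi'\|^2\leq r$ and $|\chi(q)|\leq r\wedge\rho(q)$.
Let $Y = L_\chi(\xi)$ and $y = \|Y\|_4$.
If $T=1$, then $\|\xi_1\|_4\leq1$ by Lemma~\ref{lem:barrier}.
So, in both cases, $Y$ is within distance $r$ of $\xi_s-\xi_{s'}$ in $L^4$.

We shall prove that
\begin{equation}\label{eq:goal}
y \leq C(\sqrt r+w^{-2}).
\end{equation}
This gives the lemma when $r\geq w^{-6}$.
When $r<w^{-6}$, Lemma~\ref{lem:barrier}.\ref{it:incr} directly gives $\|\xi_s-\xi_{s'}\|_4 \leq 2w\sqrt r \leq 2r^{1/3}$.

To prove \eqref{eq:goal}, we may assume that $y\geq\sqrt r$.
In particular $y \geq w^{-4}$, so negligible terms can be absorbed in all the bounds below.
For every $h\in\cH_N$, we have $|\partial_hY| \leq \sqrt r\,\|h'\|$, and hence
\begin{equation}\label{eq:dY}
\bE\bigl[\bigl|\partial_h|Y|^3\bigr|\bigr] \leq 3y^3\|h'\|, \qquad w^{-5}\,\bE\bigl[\bigl|\nabla|Y|^3\bigr|\bigr] \leq 9y^3.
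\end{equation}
Applying \eqref{eq:ibp1} with $h=\chi$ and $\Phi=Y^3$, we obtain
\begin{equation}\label{eq:y4}
y^4 \leq C\sqrt r\,y^3+\bR\bigl[|Y|^3\,(r\wedge\rho(q_{12}))\bigr].
\end{equation}
We split the last term according to the position of $q_{12}$.
Let $u_0$ be the power of $2$ in $[\eps^2,2\eps^2)$, and note that $u_0\geq\eta$.

\textbf{Contacts away from the endpoints:}
Let $I = [a,a+u]\subset[0,1]$ be a regular interval such that $u\geq u_0$ and $[a-u,a+2u]\subset[0,T]$.
We claim that
\begin{equation}\label{eq:window}
\bR\bigl[|Y|^3\one_{q_{12}\in I}\bigr] \leq \frac{Cy^3}{\sqrt u}.
\end{equation}
Let $g = (1-\dist(\cdot,I)/u)^+$ and $h=\hat g$.
Then $\one_I\leq h\leq2$ and, by \eqref{eq:fold},
\[
uL_h = \xi_a+\xi_{a+u}-\xi_{a-u}-\xi_{a+2u}, \qquad |h|_*\leq\frac4u, \qquad \|h'\|\leq\frac2{\sqrt u}.
\]
Fix a smooth function $f\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
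We take
\[
\Phi = |Y|^3f(M_I/\sqrt u).
\]
On $\cE\cap\{q_{12}\in I\}$, we have $M_I\leq\xi_{q_{12}}\leq\eps\leq\sqrt u$, so $\Phi = |Y|^3$.
Thus the left-hand side of \eqref{eq:window} is at most $\bR[\Phi\,h(q_{12})]$, up to a negligible term.

We now estimate the right-hand side of \eqref{eq:ibp1}.
By \eqref{eq:dY} and since $|\partial_hM_I|\leq2$, we have $\bE[|\partial_h\Phi|] \leq Cy^3/\sqrt u$.
Since $w^{-4}\leq\sqrt u$, the error term is also at most $Cy^3/\sqrt u$.

It remains to bound $\bE[\Phi L_h]$ from above.
On $\cE$, the path $\tilde\xi = \xi+\eps$ is non-negative.
Let $z$ be a point where it reaches its minimum over $I$.
Comparing $\tilde\xi$ with its chords over $[a-u,a+u]$ and $[a,a+2u]$, we get
\[
\tilde\xi_z \geq \tfrac12\tilde\xi_{a+u}-K_{[a-u,a+u]}
\qquad\text{and}\qquad
\tilde\xi_z \geq \tfrac12\tilde\xi_a-K_{[a,a+2u]}.
\]
If $\Phi\neq0$, then $\tilde\xi_z \leq 2\sqrt u+2\eps \leq 4\sqrt u$ by \eqref{eq:softmin}.
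Hence, on $\cE\cap\{\Phi\neq0\}$,
\[
uL_h \leq \tilde\xi_a+\tilde\xi_{a+u} \leq 16\sqrt u+2K_{[a-u,a+u]}+2K_{[a,a+2u]}.
\]
H\"older's inequality and Lemma~\ref{lem:concave} now give $\bE[\Phi L_h] \leq Cy^3/\sqrt u$.
This proves \eqref{eq:window}.

The set $\{q\in[0,1]:\rho(q)\geq u_0\}$ is covered by the intervals $[u,2u]$ with $u = u_0,2u_0,4u_0,\dots,T/4$ and, if $T=1$, by their images under $q\mapsto1-q$.
The bound \eqref{eq:window} applies to all of them.
Consequently,
\begin{equation}\label{eq:bulk}
\bR\bigl[|Y|^3\,(r\wedge\rho(q_{12}))\one_{\rho(q_{12})\geq u_0}\bigr] \leq Cy^3\sum_u\frac{r\wedge2u}{\sqrt u} \leq C\sqrt r\,y^3.
\end{equation}

\textbf{Contacts near the endpoints:}
Let $h = \dist(\cdot,\R\setminus[0,2u_0])$.
It is admissible and non-negative, and it agrees with $\rho$ on $[0,u_0]$.
Moreover, $|h|_*\leq4$ and $\|h'\| = \sqrt{2u_0} \leq Cw^{-3}$.
By Lemma~\ref{lem:barrier}.\ref{it:incr}, we have $|L_h| \leq 2w\sqrt{u_0} \leq Cw^{-2}$ on $\cE$.
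If $T=1$, the function $h(1-\cdot)$ has the same properties near $1$.
Applying \eqref{eq:ibp1} with $\Phi = |Y|^3$ and using \eqref{eq:dY}, we get
\begin{equation}\label{eq:ends}
\bR\bigl[|Y|^3\,\rho(q_{12})\one_{\rho(q_{12})\leq u_0}\bigr] \leq Cw^{-2}y^3.
\end{equation}
Inserting \eqref{eq:bulk} and \eqref{eq:ends} into \eqref{eq:y4} and dividing by $y^3$ gives \eqref{eq:goal}.
\end{proof}

\subsection{Repulsion from the barrier}
\label{sec:repulsion}

\begin{proof}[Proof of Lemma~\ref{lem:repulsion}]
Fix an admissible function $h\geq0$ that vanishes at $0$, equals $1$ on $I$, and is piecewise affine with dyadic break points.
By Lemma~\ref{lem:tight}, $\|L_h\|_1$ is bounded uniformly in $N$.
By \eqref{eq:ibp1} with $\Phi=1$, so is $\bR[h(q_{12})]$.

Let $f\colon\R\to[0,1]$ be smooth and non-increasing, with bounded derivative and $f'\leq-1/4$ on $[-1,1]$.
We apply \eqref{eq:ibp1} to $\Phi = f(M_I/\delta)$.
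Since $\partial_hM_I=1$, we obtain
\[
\frac1{4\delta}\,\bP(|M_I|\leq\delta) \leq -\bE[\partial_h\Phi] \leq \bR[h(q_{12})]+\|L_h\|_1+o(1).
\]
On $\cE$, we have $M_I\geq-2\eps$ by \eqref{eq:softmin}.
Hence, for large $N$, the event $\cE\cap\{\min_I\xi<\delta\}$ is contained in $\{|M_I|\leq\delta\}$.
The lemma follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:two} and~\ref{thm:many}}
\label{sec:overlap}

For dyadic rationals $0<a<b<1$, let $h_{a,b}$ be the continuous function equal to $0$ on $[0,a]$, to $1$ on $[b,1]$, and affine in between.
Then $L_{h_{a,b}}(\xi) = (\xi_b-\xi_a)/(b-a)$.
We apply Lemma~\ref{lem:ibp} with $\Phi=1$, and we evaluate the left-hand side with Remark~\ref{rem:linear} and Lemma~\ref{lem:mean}.
For any deterministic functions $\Psi_N$ of $x_1,\dots,x_n$ with values in $[0,1]$, this gives
\begin{equation}\label{eq:master}
\bE\Bigl[\Psi_N\Bigl(n\,h_{a,b}(q_{1,n+1})-\sum_{l=2}^nh_{a,b}(q_{1l})\Bigr)\Bigr]
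= \bE[\Psi_N]\Bigl(1-\frac1{b-a}\int_a^b\zeta_N(s)\dd s\Bigr)+o(t^{-1/2}).
\end{equation}

\subsection{Two samples}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
With $n=1$ and $\Psi_N=1$, \eqref{eq:master} reads
\[
\sqrt t\,\Bigl(\bE[1-h_{a,b}(q_{12})]-\frac{\beta_c}\beta\Bigr) \xrightarrow[N\to\infty]{} -\frac1{\beta(b-a)}\int_a^b\gamma(s)\dd s.
\]
Fix $s\in(0,1)$.
We have $1-h_{a,b}\leq\one_{[0,s)}$ if $b<s$, and $1-h_{a,b}\geq\one_{[0,s]}$ if $a>s$.
We let $a$ and $b$ tend to $s$ from either side.
Since $\gamma$ is continuous, both $\bP(q_{12}<s)$ and $\bP(q_{12}\leq s)$ equal $\zeta_N(s)+o(t^{-1/2})$.

It follows that $\sqrt t\,\bP(a\leq q_{12}\leq b)$ converges to $(\gamma(a)-\gamma(b))/\beta$ for all $0<a<b<1$.
Finally, $-\gamma'(s)$ equals $(2\pi)^{-1/2}s^{-3/2}(1-s)^{-3/2}$ if $\beta>\beta_c$, and $(2\pi)^{-1/2}s^{-3/2}(1-s)^{-1/2}$ if $\beta=\beta_c$.
\end{proof}

\subsection{Several samples}

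We first state the Ghirlanda--Guerra identities with the precision that we need.

\begin{lemma}\label{lem:GG}
Let $s\in(0,1)$ and $1\leq i\leq n$.
For any $\Psi_N$ as in \eqref{eq:master},
\[
n\,\bE\bigl[\Psi_N\one_{q_{i,n+1}>s}\bigr] = \bE\bigl[\Psi_N\,\bigl(\#\{l\leq n:q_{il}>s\}-\zeta_N(s)\bigr)\bigr]+o(t^{-1/2}).
\]
\end{lemma}

\begin{proof}
By exchangeability, we may take $i=1$. Note that $l=1$ is then counted on the right-hand side.
Choose dyadic rationals $a<s<b$.
In \eqref{eq:master}, replace $h_{a,b}$ with $\one_{(s,1]}$ and the average of $\zeta_N$ with $\zeta_N(s)$.
By Theorem~\ref{thm:two}, this changes each side by at most $C(\gamma(a)-\gamma(b))\,t^{-1/2}+o(t^{-1/2})$.
We conclude by letting $a$ and $b$ tend to $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Write $\zeta_k = \zeta_N(s_k)$ for $1\leq k\leq m$, and set $\zeta_0=0$ and $\zeta_{m+1}=1$.
For large $N$, this sequence is increasing.
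Let $\pi = (\pi_1,\dots,\pi_m)$ be a sequence of finer and finer partitions of $\{1,\dots,n\}$.
We complete it with the one-block partition $\pi_0$ and the partition $\pi_{m+1}$ into singletons.
For $B\in\pi_k$, let $c_k(B)$ be the number of blocks of $\pi_{k+1}$ contained in $B$.
Define
\begin{equation}\label{eq:product}
P_n(\pi) = \frac1{(n-1)!}\prod_{k=0}^m\ \prod_{B\in\pi_k}\ \prod_{j=1}^{c_k(B)-1}(j\zeta_{k+1}-\zeta_k).
\end{equation}
We show that $P_n(\pi)$ is the probability of $\pi$ for the coalescent and, up to $o(t^{-1/2})$, for the samples.
Since there are finitely many sequences $\pi$, this proves the theorem.

\textbf{The coalescent:}
Let $b_k$ be the number of blocks of $\pi_k$.
By \cite[Proposition~1.4]{BS}, the coalescent goes from $\pi_{k+1}$ to $\pi_k$ in time $-\log\theta$ with probability
\[
\frac{(b_k-1)!}{(b_{k+1}-1)!}\,\theta^{b_k-1}\prod_{B\in\pi_k}\prod_{j=1}^{c_k(B)-1}(j-\theta).
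\]
The double product has $b_{k+1}-b_k$ factors.
For $\theta = \zeta_k/\zeta_{k+1}$, this probability therefore equals
\[
\frac{(b_k-1)!\,\zeta_k^{b_k-1}}{(b_{k+1}-1)!\,\zeta_{k+1}^{b_{k+1}-1}}\prod_{B\in\pi_k}\prod_{j=1}^{c_k(B)-1}(j\zeta_{k+1}-\zeta_k).
\]
When we multiply over $k=1,\dots,m$, the prefactors telescope to $(b_1-1)!\,\zeta_1^{b_1-1}/(n-1)!$.
The numerator is the factor $k=0$ of \eqref{eq:product}, so the result is $P_n(\pi)$.

\textbf{Ultrametricity:}
Let $\mathcal T_n$ be the event that, for each $k$, the relation $q_{ij}>s_k$ is transitive on $\{1,\dots,n\}$.
By the triangle inequality,
\[
q(x,z) \geq q(x,y)\wedge q(y,z)-\frac{\log2}t.
\]
Outside $\mathcal T_n$, some overlap is thus within $(\log2)/t$ of some $s_k$.
By Theorem~\ref{thm:two}, $\bP(\mathcal T_n^c) = o(t^{-1/2})$.

\textbf{Induction on the number of samples:}
Let $\Psi^\pi$ be the indicator of the event that $\mathcal T_n$ holds and $(\Pi_{s_1},\dots,\Pi_{s_m}) = \pi$.
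It is a deterministic function of $x_1,\dots,x_n$.
We prove by induction on $n$ that
\begin{equation}\label{eq:induction}
\bE[\Psi^\pi] = P_n(\pi)+o(t^{-1/2}).
\end{equation}
For $n=1$, both $\bE[\Psi^\pi]$ and $P_1(\pi)$ equal $1$.

Assume that \eqref{eq:induction} holds for $n$.
For $1\leq k\leq m$ and $B\in\pi_k$, let $E_{k,B} = \{q_{\min B,\,n+1}>s_k\}$.
By Lemma~\ref{lem:GG},
\begin{equation}\label{eq:join}
\bE\bigl[\Psi^\pi\one_{E_{k,B}}\bigr] = \frac{\#B-\zeta_k}n\,\bE[\Psi^\pi]+o(t^{-1/2}).
\end{equation}
This formula remains true for $k=0$ and $k=m+1$ if we let $E_{0,B}$ be the whole space and $E_{m+1,B}$ be empty.

An extension $\pi'$ of $\pi$ to $\{1,\dots,n+1\}$ is specified by the last level $k\in\{0,\dots,m\}$ at which $n+1$ is not alone, and by the block $B\in\pi_k$ that it joins there.
On $\mathcal T_{n+1}$,
\[
\Psi^{\pi'} = \Psi^\pi\Bigl(\one_{E_{k,B}}-\sum_{B'\in\pi_{k+1},\,B'\subset B}\one_{E_{k+1,B'}}\Bigr).
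\]
The sizes of the blocks $B'$ add up to $\#B$.
By \eqref{eq:join} and the induction hypothesis,
\[
\bE[\Psi^{\pi'}] = \frac{c_k(B)\,\zeta_{k+1}-\zeta_k}n\,P_n(\pi)+o(t^{-1/2}) = P_{n+1}(\pi')+o(t^{-1/2}).
\]
This proves \eqref{eq:induction} for $n+1$ and completes the proof.
\end{proof}

\end{document}
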